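\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{\bf Cantor Spectrum for Quasi-periodic Schr\"odinger Operators with Zero Lyapunov Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Goldstein and Schlag proved that, for an analytic one-frequency potential and almost every frequency, the spectrum contains no interval on which the Lyapunov exponent is positive. We treat the regime of zero exponent, for any number of frequencies and without analyticity. For every non-constant $v\in C^\infty(\T^d,\R)$ and almost every $\alpha$, the Lyapunov exponent does not vanish on any interval. Consequently, every non-constant analytic one-frequency potential has Cantor spectrum for almost every frequency. At small coupling the same holds for every non-constant smooth potential on $\T^d$ and almost every frequency in a given Diophantine class. The proof continues the size of a spectral gap to complex frequencies and computes its limit at $i\infty$.
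\end{abstract}

\section{Introduction and the Main results}

We consider the quasi-periodic Schr\"odinger operator $H=H_{v,\alpha,x}$ on $\ell^2(\Z)$,
\begin{equation}\label{H}
(H_{v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n,
\end{equation}
with potential $v:\T^d=\R^d/\Z^d\to\R$, frequency $\alpha$ and phase $x$. A coupling constant $\lambda$ is absorbed in $v$ unless it is displayed. When $1,\alpha_1,\dots,\alpha_d$ are rationally independent, the spectrum $\Sigma_{v,\alpha}$ does not depend on $x$. We write $\Sigma^{ac}_{v,\alpha}$ for the almost sure absolutely continuous spectrum and $L(E)$ for the Lyapunov exponent.

We say that $\alpha\in\DC(\kappa,\tau)$ if
\[
\|j\cdot\alpha\|_{\R/\Z}\ge\kappa|j|^{-\tau}\quad\text{for all }j\in\Z^d\setminus\{0\},
\]
where $|j|=\max_i|j_i|$. For $\tau>d$, the union of these sets over $\kappa>0$ has full measure.

For small analytic potentials the spectral type is well understood. Eliasson \cite{E} obtained purely absolutely continuous spectrum at Diophantine frequencies. For $d=1$ this was made non-perturbative by Avila and Jitomirskaya \cite{AJ2}, and exponentially Liouville frequencies were treated by Liu and Yuan \cite{LY}; see also Avila \cite{A}. In these regimes $L$ vanishes on the spectrum. The shape of the spectrum is much less clear. One expects a Cantor set, but the gaps are tiny, and one has to rule out that all of them collapse in some interval.

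Where $L>0$ and $d=1$, the question is settled for analytic potentials. Goldstein and Schlag \cite{GS} proved Cantor spectrum for almost every frequency, and Ge, Jitomirskaya and You \cite{GJY2} recently proved it for every irrational one. Han, Schlag and Yang \cite{HSY} gave another proof for Diophantine frequencies. For $d\ge2$ and large coupling, the spectrum can instead be an interval \cite{GSV}.

Where $L=0$, the results in the literature put conditions on the potential. Cantor spectrum holds for the almost Mathieu operator \cite{AJ1} and more generally for Type I operators \cite{GJY1,Ge}. It holds for generic small potentials, analytic \cite{E,Pu} or finitely differentiable \cite{CG}, and for specially constructed ones \cite{HZ}. In the perturbative regime one can also open gaps by varying the coupling \cite{BPS}. On the other hand, Argentieri and Avila have announced small analytic potentials whose spectra contain intervals; see the introduction of \cite{GJY2}. So the natural counterpart of the theorem of Goldstein and Schlag is a statement for every potential and almost every frequency. This is our main theorem.

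\begin{theorem}\label{main}
Let $d\ge1$ and let $v\in C^\infty(\T^d,\R)$ be non-constant. For Lebesgue almost every $\alpha\in\T^d$, the set $\{E:L(E)>0\}$ has positive measure in every interval. In particular, $\{E:L(E)=0\}$ contains no interval.
\end{theorem}

No smallness, genericity or analyticity of $v$ is assumed. Combined with known results, Theorem \ref{main} gives the following.

\begin{theorem}\label{cantor}
Let $v\in C^\infty(\T^d,\R)$ be non-constant.
\begin{enumerate}
\item[(1)] If $d=1$ and $v$ is real analytic, then $\Sigma_{v,\alpha}$ is a Cantor set for almost every $\alpha$.
\item[(2)] If $d=1$, or if $v$ is real analytic, then $\Sigma^{ac}_{v,\alpha}$ is nowhere dense for almost every $\alpha$.
\item[(3)] There is $\lambda_0=\lambda_0(v,\kappa,\tau)>0$ such that, for each $0<|\lambda|<\lambda_0$, $\Sigma_{\lambda v,\alpha}$ is a Cantor set for almost every $\alpha\in\DC(\kappa,\tau)$.
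\end{enumerate}
\end{theorem}

\begin{remark}
The exceptional set of frequencies depends on $v$ and is not explicit. By the announced examples of Argentieri and Avila, it cannot be removed in general. We do not decide whether it can be removed for trigonometric polynomials.
\end{remark}

The idea of the proof is as follows. The gap with label $k\in\Z^d$ is collapsed when there are two independent Bloch waves whose multiplier $a$ satisfies $a^{-2}=e^{2\pi ik\cdot\alpha}$. The obstruction to this is one complex number, formally
\[
R_k(\alpha)=\hat v(k)+\sum_{j\ne0,k}\frac{\hat v(k-j)\,\hat v(j)}{a\,(1-e^{2\pi ij\cdot\alpha})(1-e^{2\pi i(k-j)\cdot\alpha})}+\cdots .
\]
This expression makes sense for complex $\alpha_1$ even if $v$ is not analytic. If $k_1>0$ and $\Im\alpha_1\to+\infty$, then $a\to\infty$ and $R_k\to\hat v(k)$, however large $v$ is. Suppose that $L$ vanishes on an interval for a set of frequencies of positive measure. For large $k$ we construct such an obstruction as a holomorphic function on a domain that reaches from this set to $i\infty$. It vanishes on a part of the boundary of positive length, hence identically, so $\hat v(k)=0$. Trigonometric polynomials are then excluded by the first non-zero term at $i\infty$.

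Several ingredients are borrowed. The continuation of Weyl functions through an interval of zero exponent is due to Kotani \cite{K}, and was applied to Cantor spectrum in \cite{AJ1}. Sending a complex parameter to infinity is modelled on Herman's treatment of the phase \cite{H1}. Complex frequencies and the resulting uniqueness properties are known in KAM theory \cite{H2,CMS}. Our Newton scheme uses Moser's counterterms \cite{M} and the factorization of the linearized equation from \cite{LM}.

\section{Preliminaries}

\subsection{Cocycles}
For $A:\T^d\to\mathrm{SL}(2,\C)$, the Lyapunov exponent of the cocycle $(\alpha,A)$ is
\[
L(\alpha,A)=\inf_{n\ge1}\frac1n\int_{\T^d}\ln\|A(x+(n-1)\alpha)\cdots A(x)\|\,dx .
\]
We put $L(E)=L(\alpha,S_{v,E})$, where $S_{v,E}=\left(\begin{smallmatrix}E-v&-1\\1&0\end{smallmatrix}\right)$. It is an upper semicontinuous, hence Borel, function of $(\alpha,E)$. A real $E$ lies outside $\Sigma_{v,\alpha}$ exactly when $(\alpha,S_{v,E})$ is uniformly hyperbolic \cite{J}. The set $\Sigma_{v,\alpha}$ has no isolated points \cite{AS}.

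\subsection{The Weyl function and the integrated density of states}
Let $G^-(x,E)$ be the $(0,0)$ entry of the resolvent of $H$ restricted to $n\le0$. Let $G^+(x,E)$ be the $(1,1)$ entry of the resolvent of $H$ restricted to $n\ge1$. Define
\[
m(x,E)=-1/G^-(x,E)\quad(\Im E>0),\qquad m(x,E)=-G^+(x,E)\quad(\Im E<0).
\]
Thus $m=u_1/u_0$, where $u$ is the solution of $Hu=Eu$ that is square summable at $-\infty$, respectively at $+\infty$. In both half-planes $\Im m>0$ and
\begin{equation}\label{ric}
m(x,E)+\frac1{m(x-\alpha,E)}=E-v(x).
\end{equation}
For $\Im E>0$ this gives $m(x,E)=E-v(x)+G^-(x-\alpha,E)$. Differentiating the resolvents, we get for bounded non-real $E$, uniformly in $\alpha$ and $x$,
\begin{equation}\label{der}
|\partial_x^\beta m(x,E)|\le C_\beta|\Im E|^{-(\beta_1+\dots+\beta_d)-1}.
\end{equation}

The integrated density of states $N$ is continuous. By the Thouless formula \cite{AS}, for $\Im E>0$,
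\begin{equation}\label{thou}
w(E):=\int_{\T^d}\log m(x,E)\,dx=\int\log(E-t)\,dN(t),\qquad\Re w(E)=L(E)>0,
\end{equation}
with principal logarithms. For real $E$ we have $L(E)=\lim_{\varepsilon\downarrow0}L(E+i\varepsilon)$.

\subsection{Fourier series and complex shifts}
Write $e(t)=e^{2\pi it}$, $e_k(x)=e(k\cdot x)$, $\jb j=1+|j|$ and $\int f=\hat f(0)$. For $s\ge0$ and $y\ge0$ let
\[
|f|_s=\sum_{j\in\Z^d}|\hat f(j)|\,\jb j^s\,e^{2\pi y\max(j_1,0)}.
\]
We take $y=0$ unless stated otherwise. These norms are submultiplicative and logarithmically convex in $s$. With constants independent of $y$,
\begin{equation}\label{tame}
\begin{gathered}
|fg|_s\le C_s(|f|_s|g|_0+|f|_0|g|_s),\qquad |f|_r|g|_s\le|f|_{r+s}|g|_0+|f|_0|g|_{r+s},\\
|(1+f)^{-1}|_s\le C_s(1+|f|_s)\quad\text{if }|f|_0\le\tfrac12 .
\end{gathered}
\end{equation}

For $\alpha\in\C^d$, define the formal series $f^\pm$ by
\[
\widehat{f^\pm}(j)=e(\pm j\cdot\alpha)\hat f(j).
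\]
For real $\alpha$ this is $f(\cdot\pm\alpha)$. We have $(fg)^+=f^+g^+$ whenever $f,g,f^+,g^+$ converge absolutely, and likewise for the minus sign.

\section{Some known results}

Theorem \ref{main} uses only the following two lemmas.

\begin{lemma}[\cite{K,S}]\label{kot}
Let $1,\alpha_1,\dots,\alpha_d$ be rationally independent, and let $Z=\{E\in\R:L(E)=0\}$. Then $\Sigma^{ac}_{v,\alpha}$ is the essential closure of $Z$. For almost every $(x,E)\in\T^d\times Z$ we have $m(x,E+i0)=m(x,E-i0)$.
\end{lemma}

\begin{lemma}[Riesz--Privalov; Chapter 6, \cite{Po}]\label{priv}
Let $D$ be a Jordan domain with rectifiable boundary. Suppose that a function is continuous on $\overline D$, holomorphic in $D$, and zero on a subset of $\partial D$ of positive length. Then it vanishes identically.
\end{lemma}

The next four theorems are needed only for Theorem \ref{cantor}.

\begin{theorem}[\cite{BJ,B}]\label{cont}
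If $v$ is real analytic on $\T^d$, then $L(E)$ is continuous in $E$.
\end{theorem}

\begin{theorem}[Theorem 1.1, \cite{GJY2}; for almost every $\alpha$, \cite{GS}]\label{super}
If $v$ is real analytic on $\T$ and $\alpha$ is irrational, then $\Sigma_{v,\alpha}\cap\{L>0\}$ contains no interval.
\end{theorem}

The following is a consequence of smooth almost reducibility.

\begin{theorem}[\cite{CCYZ}; compare \cite{E}]\label{local}
Given $d,\kappa,\tau,K$, there are $r$ and $\varepsilon>0$ with the following property. Let $\alpha\in\DC(\kappa,\tau)$, and let $A\in C^\infty(\T^d,\mathrm{SL}(2,\R))$ be $\varepsilon$-close in $C^r$ to a constant in $\mathrm{SL}(2,\R)$ of norm at most $K$. Then $(\alpha,A)$ is uniformly hyperbolic or $L(\alpha,A)=0$.
\end{theorem}

\begin{theorem}[\cite{AK}]\label{ak}
Let $v\in C^\infty(\T,\R)$. For almost every $\alpha$, and almost every $E$ with $L(E)=0$, the cocycle $(\alpha,S_{v,E})$ is smoothly conjugate to a constant, possibly on a finite cover of $\T$.
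\end{theorem}

\section{Bloch waves on an interval of zero exponent}

From now on $\sigma=d+1$. In this section $I$ is a bounded open interval, and $\cA\subset\DC(\kappa,\sigma)$ is a compact set of frequencies for which $L=0$ almost everywhere on $I$. Let $\Omega=(\C\setminus\R)\cup I$.

\begin{lemma}\label{ext}
For $\alpha\in\cA$, the function $m$ extends to $\T^d\times\Omega$ with $\Im m>0$. The map $(\alpha,E)\mapsto m(\cdot,E)\in C^\infty(\T^d)$ is continuous on $\cA\times\Omega$ and holomorphic in $E$.
\end{lemma}

\begin{proof}
Fix $\alpha\in\cA$. By Lemma \ref{kot}, for almost every $x$ the bounded function $1/(m+i)$ has equal boundary values from the two sides, almost everywhere on $I$. By Morera's theorem it is holomorphic on $\Omega$. By the open mapping theorem its values stay in the disc $\{1/(\zeta+i):\Im\zeta>0\}$. Hence $m(x,\cdot)$ is holomorphic on $\Omega$ for these $x$.

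Let $[E_0-r,E_0+r]\subset I$. Suppose that $F$ is holomorphic on $\Omega$ and that $|F(E)|\le M|\Im E|^{-n}$ for $|E-E_0|\le r$. On the circle $|E-E_0|=r$ we have $|(E-E_0)^2-r^2|=2r|\Im E|$. The maximum principle, applied to $((E-E_0)^2-r^2)^nF(E)$, gives
\begin{equation}\label{maxp}
|F(E)|\le(3/r)^nM\qquad\text{for }|E-E_0|\le r/2.
\end{equation}

By \eqref{der} and \eqref{maxp}, the extensions $m(x,\cdot)$ are locally uniformly bounded on $\Omega$. Off the real axis, $m$ is continuous in $(\alpha,x)$ by strong resolvent convergence. Vitali's theorem now gives the extension for every $x$, and its continuity in $(\alpha,x,E)$. The minimum principle gives $\Im m>0$.

Finally, apply \eqref{der} and \eqref{maxp} to the difference quotients of $m$ in $x$, of every order. All $x$-derivatives then exist and are locally bounded on $\Omega$, uniformly in $\alpha\in\cA$. The lemma follows.
\end{proof}

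The first integral in \eqref{thou} extends $w$ holomorphically to $\Omega$, and $\Re w=0$ on $I$. Put $a=e^w$ and $b=a^{-2}$. Since $\alpha$ is Diophantine, the equation
\[
g(x+\alpha)-g(x)=\log m(x,E)-w(E),\qquad\int g=0,
\]
has a unique smooth solution. Define
\[
\psi=e^g,\qquad\omega=\psi^2\,\partial_Em .
\]
These depend on $(\alpha,E)$ in the same way as $m$ does in Lemma \ref{ext}. Since $m=a\psi(\cdot+\alpha)/\psi$, equation \eqref{ric} and its derivative in $E$ give
\begin{gather}
\psi(\cdot+\alpha)+b\,\psi(\cdot-\alpha)+a^{-1}(v-E)\psi=0,\label{bloch}\\
\omega-b\,\omega(\cdot-\alpha)=\psi^2,\qquad\int\frac{\omega}{\psi\,\psi(\cdot+\alpha)}=a\,w'(E).\label{omega}
\end{gather}

We now fix one frequency $\alpha_*\in\cA$ and use $w$ as the parameter.

\begin{lemma}\label{strip}
For $\alpha=\alpha_*$, the function $w$ maps $I$ bijectively onto $iJ_0$, where $J_0\subset(0,\pi)$ is an open interval. For every compact interval $J\subset J_0$, it has a holomorphic inverse $E_*(w)$ near the half-strip
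\[
\cS=\{\Re w\ge0,\ \Im w\in J\}.
\]
Let $\psi_*,\omega_*$ be the functions $\psi,\omega$ at $(\alpha_*,E_*(w))$. Then, on $\cS$,
\begin{equation}\label{bounds}
|\psi_*-1|_s+|1/\psi_*-1|_s+|\omega_*-1|_s\le\frac{C_s}{|a|},\qquad|E_*|\le C|a|,\qquad|a\,w'(E_*)|\ge c>0.
\end{equation}
For $y>0$, the first bound holds with right side $C_s(1+|v|_{s+\sigma})/|a|$ whenever this quantity is small enough, uniformly in $y$.
\end{lemma}

\begin{proof}
We have $\Re w=0$ on $I$ and $\Re w>0$ above it. So $w'\ne0$ on $I$, which proves the first statement. In the upper half-plane $\Im w'=\Im\int(E-t)^{-1}dN(t)<0$. Hence $w$ is injective there, because the half-plane is convex.

We claim that its image contains $\cS_0=\{\Re w>0,\ \Im w\in J_0\}$. The image is open and meets $\cS_0$, so it suffices to show that it is relatively closed. Let $\Im E_n>0$ and $w(E_n)\to w_0\in\cS_0$. The sequence $E_n$ is bounded, since $\Re w\to\infty$ at infinity. Suppose that it has a real limit point $E$. The function $\Im w$ is continuous up to the real axis, with boundary value $\pi(1-N)$. Thus $\pi(1-N(E))\in J_0$, and $E\in I$ by the monotonicity of $N$. This forces $\Re w_0=0$, a contradiction. The claim follows. The inverse continues across $iJ_0$ because $w'\ne0$ on $I$.

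On bounded parts of $\cS$, \eqref{bounds} follows by compactness. At infinity $w=\log E+O(1/E)$, so $E_*/a\to1$ and $aw'(E_*)\to1$. Let $\epsilon=(1+|v|_{s+\sigma})/|E|$ be small, with any $y\ge0$. Then \eqref{ric} can be solved by contraction in the algebra with norm $|\cdot|_{s+\sigma}$. The solution has modulus greater than $2$ on $\T^d$, so it corresponds to a solution decaying at $-\infty$, and equals $m$. This gives
\[
|m/E-1|_{s+\sigma}+|\partial_Em-1|_{s+\sigma}\le C\epsilon.
\]
Hence $|g|_s\le C\epsilon$, and the remaining bounds follow.
\end{proof}

\section{Bloch waves with complex frequency}

Let $\alpha\in\C^d$, $k\in\Z^d$ and $b=e(k\cdot\alpha)$. We call $(\alpha,k)$ \emph{$\gamma$-admissible} if
\begin{equation}\label{adm}
\begin{aligned}
|1-e(j\cdot\alpha)|&\ge\gamma\jb j^{-\sigma}\max\{1,|e(j\cdot\alpha)|\}&&(j\ne0),\\
|1-e((k-j)\cdot\alpha)|&\ge\gamma\jb j^{-\sigma}\max\{1,|e((k-j)\cdot\alpha)|\}&&(j\ne k).
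\end{aligned}
\end{equation}
Put $S=30\sigma$ and
\[
\cL_U\psi=\psi^++b\psi^-+U\psi,\qquad\|\psi\|_s=|\psi|_s+|\psi^+|_s+|b\psi^-|_s .
\]
The next theorem turns an approximate solution of $\cL_U\psi=0$ into an exact one, at the cost of two scalar corrections of $U$. Its constants do not depend on $k$, $\Im\alpha$ or $y$.

\begin{theorem}\label{kam}
For $\gamma,K>0$ there is $\eta=\eta(d,\gamma,K)>0$ with the following property. Let $y\ge0$, let $(\alpha,k)$ be $\gamma$-admissible, and let $\psi_0,U_0,\omega_0$ satisfy
\begin{gather}
\|\psi_0\|_S,\ |1/\psi_0|_S,\ |(1/\psi_0)^+|_S,\ |U_0|_S,\ |\omega_0|_0\le K,\qquad\Big|\int\frac{\omega_0}{\psi_0\psi_0^+}\Big|\ge\frac1K,\label{h1}\\
|\cL_{U_0}\psi_0|_0\le\eta,\qquad|\omega_0-b\omega_0^--\psi_0^2|_\sigma\le\eta,\qquad|\hat\omega_0(k)|\le\eta.\label{h2}
\end{gather}
Then there are a function $\psi$ with $\|\psi-\psi_0\|_\sigma\le1$ and numbers $\mu,\rho$ such that
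\begin{equation}\label{exact}
\cL_U\psi=0,\qquad U=U_0+\mu+\rho\,e_k\psi_0^{-2}.
\end{equation}
For fixed $\gamma$ and $K$, the solution that we construct has the following properties.
\begin{enumerate}
\item[(i)] It is the same for all $y$ for which the hypotheses hold.
\item[(ii)] $\|\psi-\psi_0\|_0\to0$ as $|\cL_{U_0}\psi_0|_0\to0$, uniformly in the other data.
\item[(iii)] Let the data depend on a parameter in $\cD\subset\C$, with $k$ fixed and the hypotheses valid throughout. If $\alpha$ and the Fourier coefficients of $\psi_0,1/\psi_0,U_0$ are continuous on $\cD$ and holomorphic in its interior, then so is $\rho$.
\end{enumerate}
\end{theorem}

\begin{proof}
Here $C$ and $c$ depend only on $d,\gamma,K$. Let $\chi=\psi_0^{-2}$.

\emph{Step 1: the linearized equation.} Suppose that
\begin{equation}\label{near}
\|\psi-\psi_0\|_\sigma+|U-U_0|_\sigma\le c_1,
\end{equation}
where $c_1$ is a small constant. Put
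\[
f=\cL_U\psi,\qquad p=\psi\psi^+,\qquad B_s=1+\|\psi\|_s+|U|_s .
\]
Then $B_\sigma\le C$. By \eqref{tame} and a Neumann series, $f$, $1/\psi$, $(1/\psi)^+=1/\psi^+$ and $1/p$ are bounded by $CB_s$ in $|\cdot|_s$, for $s\le S$. Also $q=\int\chi\psi^2$ satisfies $|q-1|\le1/2$.

Define two operators and a linear functional by
\begin{gather*}
\Pi h=h-\frac{\hat h(k)}q\,e_k\chi\psi^2,\qquad
\Lambda h=\sum_{j\ne k}\frac{\hat h(j)}{1-e((k-j)\cdot\alpha)}\,e_j,\qquad
\ell(h)=\int\frac{\Lambda\Pi h}p .
\end{gather*}
Then $\widehat{\Pi h}(k)=0$ and $\Lambda h-b(\Lambda h)^-=h-\hat h(k)e_k$. Since $|\hat h(k)|\,|e_k|_s\le|h|_s$, \eqref{tame} and \eqref{adm} give
\begin{equation}\label{ops}
|\Pi h|_s\le C(|h|_s+|h|_0B_s),\qquad|\Lambda h|_s+|b(\Lambda h)^-|_s\le C|h|_{s+\sigma}.
\end{equation}
In particular $|\ell(h)|\le C|h|_\sigma$.

Write $\psi^2=\omega_0-b\omega_0^-+h_0$, so that $|h_0|_\sigma\le\eta+Cc_1$. The $k$-th coefficient of $\omega_0-b\omega_0^-$ is zero. Therefore
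\[
\Lambda\Pi(\psi^2)=\omega_0-\hat\omega_0(k)e_k+\Lambda\Pi h_0 .
\]
By \eqref{h1} and \eqref{h2}, $|\ell(\psi^2)|\ge1/(2K)$ if $c_1$ and $\eta$ are small. So we can set
\[
\mu'=-\frac{\ell(\psi f)}{\ell(\psi^2)},\qquad
\rho'=-\frac{\widehat{\psi f}(k)+\mu'\,\widehat{\psi^2}(k)}q,\qquad
Q=\mu'+\rho'e_k\chi .
\]
Then $h:=\psi f+Q\psi^2$ equals $\Pi(\psi f+\mu'\psi^2)$, and $\xi=-\Lambda h$ satisfies
\[
\xi-b\xi^-=-h,\qquad\int\xi/p=0.
\]
By the first line of \eqref{adm}, we can solve $\varphi^+-\varphi=\xi/p$ with $\int\varphi=0$ and $|\varphi|_s+|\varphi^+|_s\le C|\xi/p|_{s+\sigma}$.

Put $u=\psi\varphi$. Then $u^+=\psi^+\varphi^+$ and $\psi u^+-\psi^+u=\xi$. Writing this as $u=(\psi u^+-\xi)(1/\psi)^+$ and shifting back, we get
\begin{equation}\label{uminus}
bu^-=\big((b\psi^-)u-b\xi^-\big)/\psi .
\end{equation}
So $u^-$ converges absolutely as well. Now $\psi\,\cL_Uu-u\,\cL_U\psi=\xi-b\xi^-=-h$, that is,
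\begin{equation}\label{lin}
f+\cL_Uu+Q\psi=uf/\psi .
\end{equation}

Let $F_s=|f|_s+|f|_\sigma B_s$. We have $|\mu'|+|\rho'|\le C|f|_\sigma$. From \eqref{tame}, \eqref{ops} and \eqref{uminus} we obtain in turn
\begin{equation}\label{est}
|Q|_s+|h|_s\le CF_s,\qquad|\xi|_s+|b\xi^-|_s\le CF_{s+\sigma},\qquad\|u\|_s\le CF_{s+2\sigma},
\end{equation}
as long as all indices are at most $S$.

\emph{Step 2: the iteration.} Put $\varepsilon=|f|_0$ and $B=B_S$. Interpolation gives $|f|_{3\sigma}\le C\varepsilon^{9/10}B^{1/10}$ and $B_{3\sigma}\le CB^{1/10}$. Hence, by \eqref{est},
\begin{equation}\label{Delta}
\begin{gathered}
\Delta:=\|u\|_\sigma+|Q|_\sigma+|\mu'|+|\rho'|\le C\varepsilon^{9/10}B^{1/5},\\
\|u\|_{S-2\sigma}+|Q|_S\le CB.
\end{gathered}
\end{equation}
Let $P_M$ be the projection onto the modes with $\jb j\le M$. Replace $(\psi,U)$ by $(\psi+P_Mu,\,U+Q)$. By \eqref{lin}, the new error is
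\[
uf/\psi+Q\,P_Mu-\cL_U(u-P_Mu).
\]
So the new values $\varepsilon',B'$ satisfy
\begin{equation}\label{step}
\varepsilon'\le C\big(\Delta\varepsilon+\Delta^2+\min\{\Delta,M^{-28\sigma}B\}\big),\qquad B'\le CM^{2\sigma}B .
\end{equation}

Start from $(\psi_0,U_0)$. Let $t_n=\eta^{(4/3)^n}$, and use $M=t_n^{-1/(8\sigma)}$ at step $n$. We claim that $\varepsilon\le t_n$ and $B\le t_n^{-1}$ at step $n$, if $\eta$ is small. This holds for $n=0$. If it holds at step $n$, then
\[
\Delta\le Ct_n^{7/10},\qquad\varepsilon'\le C(t_n^{7/5}+t_n^{5/2})\le t_{n+1},\qquad B'\le Ct_n^{-5/4}\le t_{n+1}^{-1}.
\]
Also $C\sum_nt_n^{7/10}\le c_1$, so \eqref{near} is preserved. Thus the iteration converges to a solution of \eqref{exact}.

The formulas do not involve $y$, which gives (i). By \eqref{Delta} and \eqref{step}, the correction at each fixed step tends to $0$ with the initial error. The corrections are dominated by $Ct_n^{7/10}$, so (ii) follows. Under the assumptions of (iii), the Fourier coefficients at each step are obtained from the previous ones by uniformly convergent sums and by division by non-vanishing functions. They are therefore continuous on $\cD$ and holomorphic in its interior. The same holds for the uniformly convergent sum $\rho$ of the numbers $\rho'$.
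\end{proof}

\section{Proof of Theorems \ref{main} and \ref{cantor}}

\noindent\textbf{Proof of Theorem \ref{main}.}
Suppose that the theorem fails. Then there is a bounded open interval $I$, with rational endpoints, such that $\int_IL(E)\,dE=0$ for a set of frequencies of positive measure. This set is Borel. So it contains a compact set $\cA\subset\DC(\kappa,\sigma)$ of positive measure, for some $\kappa>0$, and Section 4 applies.

\medskip
\emph{Step 1: choice of the label.} After permuting the coordinates, there are $k=(k_1,k')\in\Z\times\Z^{d-1}$ with $k_1=|k|$ arbitrarily large, of one of the following two kinds.
\begin{enumerate}
\item[(A)] If $v$ is not a trigonometric polynomial, we take $k$ with $\hat v(k)\ne0$. This is possible because the support of $\hat v$ is infinite and symmetric.
\item[(B)] If $v$ is a trigonometric polynomial, let $D=\max\{|j|:\hat v(j)\ne0\}\ge1$. We may write $v=\sum_{|i|\le D}v_i(x')e(ix_1)$ with $v_D\ne0$. For any $n\ge1$ we take $k=(nD,k')$ with $\widehat{v_D^{\,n}}(k')\ne0$. Necessarily $|k'|\le nD$.
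\end{enumerate}
The primed variables are absent if $d=1$.

By Fubini's theorem, we can fix $\alpha'$ so that $\cA'=\{z\in\R:(z,\alpha')\in\cA\}$ has positive measure. Let $z_*$ be a density point of $\cA'$, and put $\alpha_*=(z_*,\alpha')$. Fix a compact interval $J$ of positive length as in Lemma \ref{strip}.

From now on $\alpha=(z,\alpha')$ with $z\in\C$. We will take $\delta>0$ small, and then $k_1$ large. In Steps 3 and 4, $o(1)$ denotes a quantity that can be made uniformly small in this way.

\medskip
\emph{Step 2: the domain.} Let $V=(z_*-\delta,z_*+\delta)$, with $\delta$ so small that $|\cA'\cap V|\ge\delta$. Fix $\gamma_0>0$ such that
\[
\gamma_0\le2^{-\sigma}\kappa,\qquad8\gamma_0\sum_j\jb j^{-\sigma}\le\frac{|J|}{2\pi}.
\]
We claim that, for large $k_1$, a set of $z\in\cA'\cap V$ of positive measure satisfies
\begin{gather}
\pi(l-k\cdot\alpha)\in J\quad\text{for some }l\in\Z,\label{lab}\\
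\|(k-j)\cdot\alpha\|_{\R/\Z}\ge\gamma_0\jb j^{-\sigma}\quad\text{for all }j\ne k.\label{nonres}
\end{gather}
By the Riemann--Lebesgue lemma, the measure of the set of $z\in\cA'\cap V$ satisfying \eqref{lab} tends to $|\cA'\cap V||J|/\pi\ge\delta|J|/\pi$, uniformly in $k'$. For \eqref{nonres} there are three cases.
\begin{itemize}
\item Each $j$ with $|j_1-k_1|\ge k_1/2$ excludes measure at most $2\gamma_0\jb j^{-\sigma}(2\delta+4/k_1)$ from $V$. The total is at most $\delta|J|/(2\pi)$ when $k_1\ge2/\delta$.
\item The $j$ with $0<|j_1-k_1|<k_1/2$ exclude at most $2\gamma_0\sum_{|j|\ge k_1/2}\jb j^{-\sigma}$, which tends to $0$.
\item If $j_1=k_1$, then $|k-j|\le2|j|$, and \eqref{nonres} follows from $\alpha\in\DC(\kappa,\sigma)$.
\end{itemize}
This proves the claim.

Choose a compact set $\cG$ of such $z$, of positive measure, on which $l$ is constant. Define
\begin{gather*}
w=w(z)=\pi i(l-k\cdot\alpha),\qquad a=e^w,\qquad b=a^{-2}=e(k\cdot\alpha),\\
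\cD=\{z\in\C:\ \Im z\ge\operatorname{dist}(\Re z,\cG),\ \Im w(z)\in J\}.
\end{gather*}
Thus $\cD$ is the part of a vertical strip above a Lipschitz graph, and $\cG\subset\partial\cD$. For $z\in\cD$ we have
\begin{equation}\label{size}
w\in\cS,\qquad|a|=e^{\pi k_1\Im z},\qquad|z-z_*|\le\delta+2\Im z .
\end{equation}

Every $z\in\cD$ has the form $z_0+\zeta$ with $z_0\in\cG$ and $|\Re\zeta|\le\Im\zeta$. For real $\phi$ and an integer $n\ge0$,
\[
|1-e(\phi+n\zeta)|\ge c\min\{1,\|\phi+n\Re\zeta\|_{\R/\Z}+n\Im\zeta\}\ge c\|\phi\|_{\R/\Z},
\]
with an absolute constant $c$. For $n<0$ the same bound holds after dividing the left side by $|e(n\zeta)|$. Hence $(\alpha,k)$ is $\gamma$-admissible for all $z\in\cD$, with $\gamma=c\gamma_0$.

\medskip
\emph{Step 3: a holomorphic function on $\cD$.} Let $\zeta=z-z_*$. We transfer functions from the frequency $\alpha_*$ to the frequency $\alpha$ by the multiplier
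\[
\widehat{TF}(j)=e(d_j\zeta)\hat F(j),\qquad d_j=\operatorname{dist}(j_1,[0,k_1]).
\]
We claim that, for every $y\ge0$,
\begin{multline}\label{T}
|TF-F|_s+|(TF)^+-F(\cdot+\alpha_*)|_s+|b(TF)^--bF(\cdot-\alpha_*)|_s\\
\le C\min\{1,|\zeta|\}\,|F-1|_{s+1}.
\end{multline}
The moduli of the three multipliers on the left are
\[
|e(d_j\zeta)-1|,\qquad|e((d_j+j_1)\zeta)-1|,\qquad|e(k_1\zeta)|\,|e((d_j-j_1)\zeta)-1|.
\]
The integers $d_j$, $d_j+j_1$ and $k_1+d_j-j_1$ are non-negative, and $\Im\zeta\ge0$. So each of these moduli is at most $|1-e(n\zeta)|$ for some $0\le n\le2|j_1|$. Since $|1-e(n\zeta)|\le\min\{2,2\pi n|\zeta|\}$, \eqref{T} follows.

With $\psi_*,\omega_*,E_*$ from Lemma \ref{strip}, evaluated at $w(z)$, set
\[
\psi_0=T\psi_*,\qquad\omega_0=T\omega_*,\qquad U_0=(v-E_*)/a .
\]
By \eqref{bounds} and \eqref{size}, for $F=\psi_*,1/\psi_*,\omega_*$ the right side of \eqref{T} is at most
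\begin{equation}\label{err}
C_s\min\{1,|\zeta|\}/|a|\le C_s'\min\{\delta+1/k_1,\ 1/|a|\}.
\end{equation}

In particular, $\psi_0\,T(1/\psi_*)$ and its shift $(\cdot)^+$ both equal $1+o(1)$ in $|\cdot|_S$. A Neumann series then bounds $1/\psi_0$ and $(1/\psi_0)^+$. Together with \eqref{omega} and \eqref{bounds}, this gives \eqref{h1} with a constant $K\ge10$ independent of $\delta$, $k$ and $z$.

By \eqref{bloch} and \eqref{omega}, the first two quantities in \eqref{h2} are bounded by a constant times \eqref{err}. The third is at most $|\omega_0|_1/k_1=o(1)$. So Theorem \ref{kam} applies for every $z\in\cD$. Writing $E=E_*-a\mu$, we obtain $\psi$ and $\rho$ with
\begin{equation}\label{sol}
a\psi^++a^{-1}\psi^-+(v-E+a\rho\,e_k\psi_0^{-2})\psi=0 .
\end{equation}
By (iii), $\rho(z)$ is continuous on $\cD$ and holomorphic in its interior. By (ii), $|\psi-\psi_*|_0=o(1)$.

\medskip
\emph{Step 4: $\rho$ vanishes.} Let $z\in\cG$. Then $\alpha\in\cA$ is real, $|\alpha-\alpha_*|<\delta$, and $w\in iJ$.

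By Lemma \ref{ext}, the function \eqref{thou} for the frequency $\alpha$ is close to that for $\alpha_*$ on compact subsets of $I$. Both are purely imaginary there. So the former takes the value $w(z)$ at some $\tilde E\in I$ with $\tilde E-E_*=o(1)$. By Section 4, the Bloch wave $\tilde\psi$ at $(\alpha,\tilde E)$ satisfies
\[
a\tilde\psi^++a^{-1}\tilde\psi^-+(v-\tilde E)\tilde\psi=0,\qquad|\tilde\psi-\psi_*|_0=o(1).
\]

Since $|a|=1$ and $a^{-2}=e(k\cdot\alpha)$, both $h=\overline{\tilde\psi}$ and $h=e_{-k}\tilde\psi$ solve the transposed equation
\[
a^{-1}h^++ah^-+(v-\tilde E)h=0.
\]
Multiply \eqref{sol} by each of them and integrate over $\T^d$. This gives
\[
\begin{pmatrix}
\int\psi\overline{\tilde\psi}&\int e_k\psi_0^{-2}\psi\overline{\tilde\psi}\\[3pt]
\int e_{-k}\psi\tilde\psi&\int\psi_0^{-2}\psi\tilde\psi
\end{pmatrix}
\begin{pmatrix}\tilde E-E\\ a\rho\end{pmatrix}=0 .
\]
The diagonal entries are $\int|\psi_*|^2+o(1)\ge c$ and $1+o(1)$. Up to $o(1)$, the other two entries are Fourier coefficients at $\pm k$ of the uniformly smooth functions $\overline{\psi_*}/\psi_*$ and $\psi_*^2$. So they are $o(1)$. The matrix is therefore invertible, and $\rho(z)=0$.

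Now fix $\delta$ and $k$ for which all of the above holds. The function $\rho$ vanishes on $\cG$. Lemma \ref{priv}, applied to the interior of $\cD\cap\{\Im z\le1\}$, and analytic continuation give $\rho\equiv0$ on $\cD$.

\medskip
\emph{Step 5: the limit $\Im z\to\infty$.} Let $z\to\infty$ in $\cD$, so that $a\to\infty$. All limits and error terms now refer to this. By \eqref{bounds}, \eqref{err} and Theorem \ref{kam}(ii),
\begin{equation}\label{one}
|\psi-1|_0\to0 .
\end{equation}
Since $\rho=0$, equation \eqref{sol} reads
\begin{equation}\label{four}
(E-W_j)\hat\psi(j)=\widehat{v\psi}(j),\qquad W_j=a\big(e(j\cdot\alpha)+e((k-j)\cdot\alpha)\big).
\end{equation}
Here $W_0=W_k=a+a^{-1}$. Taking $j=0$ and using \eqref{one}, we get $E-W_0=O(1)$. Taking $j=k$ then gives
\begin{equation}\label{key}
\widehat{v\psi}(k)=O(|\hat\psi(k)|).
\end{equation}
In case (A), \eqref{one} and \eqref{key} imply $\hat v(k)=0$, a contradiction.

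In case (B) we need a finer estimate. Let $\theta=1/(2nD)$, and choose $y$ so that $e^{2\pi Dy}=|a|^{1-\theta}$. In the norms with this $y$ we have $|v|_s/|a|=O(|a|^{-\theta})$. By the last statement of Lemma \ref{strip} and by \eqref{T}, the hypotheses of Theorem \ref{kam} hold in these norms too, with the same $\gamma$ and $K$, once $\Im z$ is large. By (i), the same function $\psi$ is bounded in these norms.

Write $\psi=\sum_i\phi_i(x')e(ix_1)$, and return to $y=0$. We have shown that
\begin{equation}\label{slices}
|\phi_i|_0=O(|a|^{-(1-\theta)i/D})\qquad(i\ge0).
\end{equation}
Let $1\le r\le n$. Since $(1-\theta)(r-1+1/D)>r-1$, the coefficient of $e(rDx_1)$ in $v\psi$ is
\begin{equation}\label{top}
\sum_{|i|\le D}v_i\,\phi_{rD-i}=v_D\,\phi_{(r-1)D}+o(|a|^{1-r}).
\end{equation}

For $0<j_1<k_1$ we have $W_j=o(|a|)$, uniformly in $j$, and hence $E-W_j=a(1+o(1))$. Also $\phi_0\to1$ by \eqref{one}. By \eqref{four}, \eqref{top} and induction on $r$,
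\[
a^r\phi_{rD}\to v_D^{\,r}\qquad(0\le r<n).
\]
Now \eqref{top} with $r=n$ gives
\[
a^{n-1}\widehat{v\psi}(k)\to\widehat{v_D^{\,n}}(k')\ne0.
\]
But $a^{n-1}\hat\psi(k)\to0$ by \eqref{slices}. This contradicts \eqref{key} and completes the proof. \qed

\bigskip
\noindent\textbf{Proof of Theorem \ref{cantor}.}
The spectrum is compact and has no isolated points, so in each part we only have to exclude intervals. We take $\alpha$ Diophantine and outside the null set of Theorem \ref{main} for the potential in question.

(1) Let $I\subset\Sigma_{v,\alpha}$ be an open interval. By Theorem \ref{main}, $L$ is positive at some point of $I$. By Theorem \ref{cont}, it is positive on a subinterval. This contradicts Theorem \ref{super}.

(2) If $v$ is analytic, then $Z=\{L=0\}$ is closed by Theorem \ref{cont}. So $\Sigma^{ac}_{v,\alpha}\subset Z$ by Lemma \ref{kot}, and Theorem \ref{main} applies.

Now let $d=1$, let $\alpha$ also be as in Theorem \ref{ak}, and let $I\subset\Sigma^{ac}_{v,\alpha}$ be an open interval. By Lemma \ref{kot}, $Z\cap I$ has positive measure. So $(\alpha,S_{v,E_0})$ is smoothly conjugate to a constant for some $E_0\in I$. For $E$ near $E_0$, the same conjugacy brings $S_{v,E}$ close to a constant. These energies lie in the spectrum, so their cocycles are not uniformly hyperbolic. By Theorem \ref{local}, applied on the finite cover, $L=0$ near $E_0$. This contradicts Theorem \ref{main}.

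(3) By Theorem \ref{local}, there is $\lambda_0(v,\kappa,\tau)>0$ such that $L$ vanishes on $\Sigma_{\lambda v,\alpha}$ whenever $|\lambda|<\lambda_0$ and $\alpha\in\DC(\kappa,\tau)$. Apply Theorem \ref{main} to $\lambda v$. \qed

\end{document}
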